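\documentclass[10pt,leqno,oneside]{amsart}
\usepackage{a4,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks

\begin{document}

\title[Concentration of entropy dissipation]
{Concentration of entropy dissipation for multi-dimensional scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study where entropy is dissipated by bounded solutions of
$\pt u=\dv_x F(u)$, and hence by upwind filtered conservation laws in
the zero-filter limit. No bound on the total variation is assumed. In
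two space dimensions we prove that the dissipation is concentrated on
the rectifiable jump set, where it is given by the Rankine--Hugoniot
formula. This is the two-dimensional case of the concentration
conjecture of De Lellis, Otto and Westdickenberg. In every dimension we
prove that the dissipation is concentrated on a set of Hausdorff
codimension one. The results hold for every $C^{d+1}$ flux such that the
Wronskian of $F''$ is non-zero almost everywhere.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Non-local conservation laws replace the flux at a point by an average
over a region of size $\alpha$, and much of their theory concerns the
limit $\alpha\to0$. For models of traffic type, convergence to the
entropy solution can now be proved without total variation bounds
\cite{CDH,KP}. For a general flux vector $F$ in $d$ dimensions, Coclite,
Karlsen and Risebro \cite{CKR} introduced the \emph{upwind filtered}
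equation, which can be written
\begin{equation}\label{eq:filter}
 \pt u_\alpha=\sum_\pm\int_{S^{d-1}}\!\int_0^\infty\!\bigl(-\Phi_\alpha'(r)\bigr)
 \int_{u_\alpha(t,x)}^{u_\alpha(t,x\pm r\theta)}
 \bigl(\theta\cdot F'(\zeta)\bigr)_\pm\,d\zeta\,dr\,dw(\theta).
\end{equation}
Here $a_\pm=\max\{\pm a,0\}$, $\Phi_\alpha$ is a rescaled non-increasing
filter, and $w$ is a measure on directions. The semi-discrete
Engquist--Osher scheme is a special case. They proved that $u_\alpha$
converges to the entropy solution \cite{Kr} of
\begin{equation}\label{eq:cl}
 \pt u=\dv_x F(u),\qquad t>0,\quad x\in\R^d,
\end{equation}
and they derived an entropy balance for \eqref{eq:filter} with an
explicit dissipation term $D_\alpha\ge0$.

The convergence of $u_\alpha$ does not tell us \emph{where} this
dissipation takes place. An upwind approximation is meant to dissipate,
in the limit, at shocks and nowhere else. The limit of $D_\alpha$ is the
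measure
\begin{equation}\label{eq:mueta}
 \mu_\eta=-\pt\eta(u)+\dv_x Q_\eta(u),\qquad Q_\eta'=\eta'F',
\end{equation}
so this is a question about the local equation. For $BV$ solutions the
answer is given by Vol'pert's chain rule \cite{Vo}. For merely bounded
data the solution has only a small fractional regularity \cite{LPT,TT}.
It is then conceivable that entropy is lost in a cascade of ever weaker
waves, at points where $u$ is continuous.

De Lellis, Otto and Westdickenberg \cite{DOW} showed that, for a
genuinely nonlinear flux, every bounded entropy solution has a
rectifiable jump set $J$ of codimension one. They left open whether
$\mu_\eta$ is concentrated on $J$, and the statement that it is has
become known as the \emph{concentration conjecture}. In one space
dimension concentration was proved by De Lellis and Rivi\`ere \cite{DR}
and, for general smooth fluxes, by Bianchini and Marconi \cite{BM}; see
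also Marconi \cite{Ma1}. These proofs use the ordering of
characteristics on the line. In several dimensions, Silvestre \cite{Si}
proved that $u$ is continuous outside $J$ and that $\mu_\eta$ vanishes
outside the \emph{closure} of $J$, and Marconi \cite{Ma2} studied the
problem through Lagrangian representations. Since $J$ may be dense,
this leaves the conjecture open. To our knowledge it has not been
proved for any genuinely multi-dimensional flux.

We prove it for $d=2$. If $\det(F'',F''')\ne0$ almost everywhere, then
every bounded entropy solution satisfies
\begin{equation}\label{eq:RH}
 \mu_\eta=\Bigl(\int_{u^+}^{u^-}\eta'(\zeta)\,
 \bigl(1,-F'(\zeta)\bigr)\cdot\nu\,d\zeta\Bigr)\,\HH^d\llcorner J,
\end{equation}
where $\nu$ is a unit normal to $J$ in space-time and $u^\pm$ are the
traces of $u$ on the sides $\pm\nu$. For $d\ge3$ we do not obtain
\eqref{eq:RH}. We prove there that $\mu_\eta$ is concentrated on a
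subset of $\R^{1+d}$ of Hausdorff dimension at most $d$, which is the
dimension of a shock. In particular, $\mu_\eta$ is singular with respect
to Lebesgue measure.

The starting point is a term that is usually discarded. Let $m_\zeta$ be
the dissipation of the Kru\v{z}kov entropy $(u-\zeta)_+$. The doubling
of variables, applied to $u$ and its translates, gives for any filter
$\rho$ supported in a ball of radius $r$
\begin{equation*}
 \int\!\!\int\rho(X-Y)\,dm_{u(Y)}(X)\,dY
 \le C\sup_{\abs h\le r}\norm{u(\cdot+h)-u}_{L^1},
\end{equation*}
locally in space-time. Thus \emph{$u$ rarely takes a value that is being
dissipated nearby}. Around a typical dissipating point there is, at each
small scale, an interval of values that $u$ almost skips. On this
interval the filtered dissipation is close to a polynomial of degree
$d+1$ in $\zeta$. When $d=2$, a non-negative cubic that vanishes at both
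ends of an interval cannot vanish inside it. The interval therefore
survives the passage to smaller scales, and the point is a jump point.

The constant in the last inequality does not depend on the shape of
$\rho$. This lets us use the thin boxes given by the scaling of the
multi-dimensional Burgers equation \cite{Si,SS}, on which a weak shock
looks like a strong one. The dissipation term in the doubling of
variables appears in kinetic proofs of uniqueness \cite{Pe}. We also
borrow De Giorgi's iteration for conservation laws from \cite{Si}, and
the use of Serre's inequality \cite{Se} for entropy solutions from
\cite{SS}.

Section~\ref{sec:main} fixes notation, states the main theorem and
proves the inequality above. Section~\ref{sec:cube} contains estimates
on a single cube, and Section~\ref{sec:persist} the passage through the
scales. We return to the zero-filter limit in Section~\ref{sec:limit}.
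Section~\ref{sec:examples} gives examples and explains the restriction
to $d=2$ in \eqref{eq:RH}.

\section{Entropy dissipation and the jump set}\label{sec:main}

Let $d\ge2$, $n=d+1$ and $X=(t,x)\in\Pi=(0,\infty)\times\R^d$. The
operators $\dv$ and $\nabla$ without subscript act on $X$. We assume
\begin{equation}\label{eq:W}
 F\in C^{d+1}(\R;\R^d),\qquad
 W:=\det\bigl(F'',\dots,F^{(d+1)}\bigr)\ne0\quad\text{a.e.}
\end{equation}
Set $A=(1,-F')$, so that $\det(A,A',\dots,A^{(d)})=\pm W$.

Let $u$ be an entropy solution of \eqref{eq:cl} with $\abs u\le M$, and
define
\[
 q(a,b)=\int_b^{\max\{a,b\}}A(z)\,dz,\qquad
 m_\zeta=-\dv q(u,\zeta),\qquad m=\int_\R m_\zeta\,d\zeta .
\]
The $m_\zeta$ are non-negative measures on $\Pi$, locally bounded
uniformly in $\zeta$, and $\mu_\eta=\int\eta''(\zeta)m_\zeta\,d\zeta$
for $\eta\in C^2$. The measure $m_\zeta$ vanishes on any open set where
$u\le\zeta$ a.e.\ or $u\ge\zeta$ a.e. Moreover,
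\begin{equation}\label{eq:kin}
 m_{\zeta'}-m_\zeta=\dv\int_\zeta^{\zeta'}A(z)\one_{\{u>z\}}\,dz .
\end{equation}
We write $m_\zeta(\varphi)=\int\varphi\,dm_\zeta$. By \eqref{eq:kin},
this is a Lipschitz function of $\zeta$ for each test function
$\varphi$. The jump set $J$ is contained in a set $\Sigma$, where
\[
 J=\Bigl\{X:\limsup_{r\to0}\frac{m(B_r(X))}{r^d}>0\Bigr\},\qquad
 \Sigma=\Bigl\{X:\liminf_{r\to0}\frac{\log m(B_r(X))}{\log r}\le d\Bigr\}.
\]
By the usual density theorem, $\HH^{d+\eps}(\Sigma)=0$ for every
$\eps>0$.

We use three published results.
\begin{itemize}
\item[(R1)] \cite{DOW} Suppose $F\in C^{2,1}_{\rm loc}$ and
$\{\zeta:p\cdot A(\zeta)=0\}$ is a null set for every $p\ne0$. Then $J$
is $d$-rectifiable, $u$ has vanishing mean oscillation at every point
outside $J$, $u$ has traces $u^\pm$ at $\HH^d$-a.e.\ point of $J$, and
$\mu_\eta\llcorner J$ equals the right-hand side of \eqref{eq:RH}.
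\item[(R2)] \cite{LPT,TT} Suppose that, on an open set $U$, $u$ takes
its values in an interval $I$ with
$\abs{\{\zeta\in I:\abs{p\cdot A(\zeta)}\le\eps\}}\le C\eps^{1/d}$ for
all unit vectors $p$ and all $\eps>0$. Then
$u\in W^{\sigma,1}_{\rm loc}(U)$ for some $\sigma>0$. (This local form
follows from the one for the Cauchy problem by finite speed of
propagation.)
\item[(R3)] \cite{Se} If $T$ is a bounded, compactly supported field of
symmetric positive semi-definite matrices on $\R^n$ whose row-wise
divergence is a finite measure, then
$\int(\det T)^{1/d}\le C_n\norm{\dv T}_{\mathcal M}^{n/d}$.
\end{itemize}
The hypothesis of (R1) follows from \eqref{eq:W}, because $W$ vanishes
at every accumulation point of the zeros of $p\cdot A$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:W}, and let $u$ be a bounded entropy solution of
\eqref{eq:cl}. Let $\xi$ be any level with $W(\xi)\ne0$.
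\begin{itemize}
\item[\bf a] If $d=2$, then $m_\xi(\Pi\setminus J)=0$. Consequently
\eqref{eq:RH} holds for every $\eta\in C^2(\R)$.
\item[\bf b] For every $d\ge2$, $m_\xi(\Pi\setminus\Sigma)=0$.
Consequently every $\mu_\eta$ is concentrated on $\Sigma$, whose
Hausdorff dimension is at most $d$.
\end{itemize}
\end{theorem}

Both parts rest on the following estimate.

\begin{lemma}\label{lem:key}
Let $0\le\varphi\in C_c^\infty(\Pi)$, and let $\rho$ be a smooth
probability density supported in $B_r(0)$, where $r$ is less than the
distance from $\supp\varphi$ to $\partial\Pi$. Then
\[
 \int\varphi(Y)\int\rho(X-Y)\,dm_{u(Y)}(X)\,dY
 \le C\sup_{\abs h\le r}\norm{u(\cdot+h)-u}_{L^1(\supp\varphi)},
\]
with $C=\norm{A}_{L^\infty(-M,M)}\norm{\nabla\varphi}_\infty$.
\end{lemma}

\begin{proof}
Put $\psi(X,Y)=\varphi(Y)\rho(X-Y)$. By the definition of $m_\zeta$, the
left-hand side equals $\iint q(u(X),u(Y))\cdot\nabla_X\psi\,dX\,dY$.
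Since $u$ is a weak solution and $q(k,u)=q(u,k)-\int_k^uA$, we also have
$\dv q(k,u)=-m_k\le0$ for each $k$. Hence
$\iint q(u(X),u(Y))\cdot\nabla_Y\psi\,dX\,dY\ge0$. Add the two, and use
$(\nabla_X+\nabla_Y)\psi=\rho(X-Y)\nabla\varphi(Y)$ together with
$\abs{q(a,b)}\le\norm A_\infty\abs{a-b}$.
\end{proof}

\section{Estimates on a cube}\label{sec:cube}

In this section $Q$ is the unit cube centered at the origin. Throughout
the paper, $\lambda Q$ denotes the open box with the same center as $Q$
and with sides $\lambda$ times as long. We consider any measurable
function $u$ on $5Q$, any $C^1$ curve $A$, and any non-negative measures
$m_z$ on $5Q$ that are related by \eqref{eq:kin}. Our nondegeneracy
condition is
\begin{equation}\label{eq:V}
 \frac12\le\frac{\det\bigl(A(z_0),\dots,A(z_d)\bigr)}
 {\prod_{a<b}(z_b-z_a)}\le2,\qquad -1\le z_0<\dots<z_d\le1 .
\end{equation}
The quotient in \eqref{eq:V} equals the determinant of the divided
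differences
\begin{equation}\label{eq:divdiff}
 \det\bigl(A[z_0],A[z_0,z_1],\dots,A[z_0,\dots,z_d]\bigr),
\end{equation}
and $A[z_0,\dots,z_p]$ is an average of $A^{(p)}/p!$. So \eqref{eq:V}
holds when $A$ is close in $C^d$ to the curve $(1,z,\dots,z^d)$. When
\eqref{eq:V} is assumed, constants depend only on $d$ and on a bound for
$\norm A_{C^1([-1,1])}$.

\begin{lemma}\label{lem:remez}
Assume \eqref{eq:V}, and let $P'=p\cdot A$ for some $p\in\R^n$. If
$p\ne0$, then $P'$ has at most $d$ zeros in $[-1,1]$. For intervals
$I\subset H\subset[-1,1]$,
\begin{equation}\label{eq:remez}
 \sup_H\abs{P'}\le C\,\frac{\abs H^d}{\abs I^{d+1}}\fint_I\abs P .
\end{equation}
If $\abs p=1$, then
$\abs{\{z\in[-1,1]:\abs{P'(z)}\le\eps\}}\le C\eps^{1/d}$.
\end{lemma}

\begin{proof}
The first claim is immediate from \eqref{eq:V}. Let
$z_0,\dots,z_d\in H$ be at mutual distance at least $\lambda$. By
Cramer's rule and \eqref{eq:V}, $A(z)=\sum_ac_a(z)A(z_a)$, where
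$\abs{c_a}$ is at most four times the modulus of the corresponding
Lagrange polynomial. Hence
\[
 \sup_H\abs{P'}\le C(\abs H/\lambda)^d\max_a\abs{P'(z_a)} .
\]
Divide $I$ into $4n$ equal parts, numbered from $0$. In the parts
numbered $4a$ and $4a+2$, choose points where
$\abs P\le4n\fint_I\abs P$. Between them lies a point $z_a$ with
$\abs{P'(z_a)}\le C\abs I^{-1}\fint_I\abs P$. This gives
\eqref{eq:remez}. For the last claim, note that a set of measure
$\lambda$ contains $n$ points at mutual distance at least $c\lambda$,
and that $\sup_{[-1,1]}\abs{p\cdot A}\ge c\abs p$.
\end{proof}

The next lemma is a De Giorgi estimate. It is important that the
constant in its conclusion does not depend on $\delta$.

\begin{lemma}\label{lem:DG}
Let $k<k+\delta\le k^*$, and suppose that
$\abs{\det(A(z_0),\dots,A(z_d))}\ge c_0\prod_{a<b}\abs{z_b-z_a}$ for all
$z_a\in[k,k+\delta]$. Set $\sigma=m_{k^*}(4Q)$. If
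$\abs{\{u>k\}\cap4Q}\le c\,\delta^{n^2}$, then
\[
 \abs{\{u>k+\delta\}\cap3Q}\le\sigma,\qquad
 m_z(2Q)\le C\sigma\quad\text{for } z\in[k+\delta,k^*].
\]
The constants $c,C>0$ depend only on $d$, $c_0$ and bounds for $k^*-k$
and $\norm A_{C^1([k,k^*])}$.
\end{lemma}

\begin{proof}
For $z\in[k,k^*]$ and $\varphi\in C_c^\infty(4Q;[0,1])$,
\eqref{eq:kin} gives
\begin{equation}\label{eq:cacc}
 m_z(\varphi)\le\sigma+C\norm{\nabla\varphi}_\infty
 \abs{\{u>z\}\cap\supp\varphi}.
\end{equation}
Let $k_\nu=k+\delta(1-2^{-\nu})$, $Q_\nu=(3+2^{-\nu})Q$ and
$V_\nu=\abs{\{u>k_\nu\}\cap Q_\nu}$. Choose $\varphi$ supported in
$Q_\nu$, equal to one on $Q_{\nu+1}$, with
$\abs{\nabla\varphi}\le C2^\nu$. Put
\[
 T=\varphi\int_{k_\nu}^{k_{\nu+1}}A(z)\otimes A(z)\,\one_{\{u>z\}}\,dz .
\]
By \eqref{eq:kin} and an integration by parts in $z$,
\[
 \dv T=\int_{k_\nu}^{k_{\nu+1}}A\,(A\cdot\nabla\varphi)\one_{\{u>z\}}\,dz
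 +\varphi\Bigl(\bigl[A(z)m_z\bigr]_{k_\nu}^{k_{\nu+1}}
 -\int_{k_\nu}^{k_{\nu+1}}A'(z)m_z\,dz\Bigr).
\]
Thus $\norm{\dv T}_{\mathcal M}\le C(\sigma+2^\nu V_\nu)$ by
\eqref{eq:cacc}. For an interval $I\subset[k,k+\delta]$,
\[
 \det\int_IA\otimes A\,dz=\frac1{n!}\int_{I^n}
 \det\bigl(A(z_0),\dots,A(z_d)\bigr)^2\,dz\ge c\abs I^{n^2}.
\]
So $\det T\ge c(\delta2^{-\nu})^{n^2}$ on
$\{u>k_{\nu+1}\}\cap Q_{\nu+1}$, and (R3) yields
\[
 V_{\nu+1}\le C(2^\nu/\delta)^{n^2/d}(\sigma+2^\nu V_\nu)^{1+1/d}.
\]
If $V_\nu>\sigma$ for all $\nu$, then
$V_{\nu+1}\le C^{\nu+1}\delta^{-n^2/d}V_\nu^{1+1/d}$. This forces
$V_\nu\to0$ when $V_0\le c\,\delta^{n^2}$. In every case
$\inf_\nu V_\nu\le\sigma$, which is the first claim. The second follows
from \eqref{eq:cacc} with a cut-off between $2Q$ and $3Q$.
\end{proof}

The substitution $(u,A(z),m_z)\mapsto(-u,A(-z),m_{-z})$ preserves
\eqref{eq:kin}. Hence Lemma~\ref{lem:DG} has a mirror image for the sets
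$\{u<k\}$.

If $u$ almost skips an interval of values and dissipates little there,
then it lies almost entirely on one side of that interval.

\begin{lemma}\label{lem:iso}
Assume \eqref{eq:V}. Let $H=(k_-,k_+)\subset[-1,1]$, and put $h=\abs H$,
$\beta=\abs{\{u\in H\}\cap4Q}$ and $\Theta=\sup_{z\in H}m_z(4Q)$. Then
\[
 \min\bigl\{\abs{\{u>k_-\}\cap4Q},\,\abs{\{u<k_+\}\cap4Q}\bigr\}
 \le Ch^{-n^2}\bigl(\Theta+\beta^{1/2}\bigr).
\]
\end{lemma}

\begin{proof}
Let $E=\{u\ge k_+\}\cap4Q$. Choose $n$ compact subintervals $I_a$ of
$H$, of length and mutual distance at least $h/(2n)$, and set
$b_a=\int_{I_a}A$. By \eqref{eq:V},
$\abs{\det(b_0,\dots,b_d)}\ge ch^{n^2}$. We have
\[
 \int_{I_a}A(z)\one_{\{u>z\}}\,dz=b_a\one_E+G_a,\qquad
 \abs{G_a}\le C\one_{\{u\in H\}}.
\]
By \eqref{eq:kin}, the divergence of this field has mass at most
$2\Theta$ on $4Q$. Solving for the partial derivatives of $\one_E$, we
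find
\[
 \nabla\one_E=\lambda+\dv G,\qquad
 \norm\lambda_{\mathcal M}\le Ch^{-n^2}\Theta,\qquad
 \abs G\le Ch^{-n^2}\one_{\{u\in H\}}.
\]
By Bogovski\u{\i}'s theorem \cite[Section III.3]{Ga}, there is a vector
field $v\in W_0^{1,2n}(4Q)$ with $\dv v=\one_E-\abs E/\abs{4Q}$ and
$\norm v_\infty+\norm{\nabla v}_{L^{2n}}\le C$. Testing with $v$ gives
\[
 \frac{\abs E\abs{4Q\setminus E}}{\abs{4Q}}=\int_E\dv v
 \le Ch^{-n^2}\bigl(\Theta+\beta^{1/2}\bigr).
\]
Finally, $\abs{\{u>k_-\}\cap4Q}=\abs E+\beta$ and
$\{u<k_+\}\cap4Q=4Q\setminus E$.
\end{proof}

We end this section with the continuity theorem of Silvestre \cite{Si}.
His nondegeneracy assumption differs from \eqref{eq:W}, so we include
the short proof. Oscillations are understood in the essential sense.

\begin{lemma}\label{lem:cont}
In the setting of Theorem~\ref{thm:main}, $\osc(u;B_r(X))\to0$ as
$r\to0$ for every $X\in\Pi\setminus J$.
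\end{lemma}

\begin{proof}
Fix $\eps\in(0,1/2)$. By \eqref{eq:divdiff}, the determinant hypothesis
of Lemma~\ref{lem:DG} holds near every point where $W\ne0$. Choose
finitely many intervals $[k,k+\delta]$ on which it holds, such that each
subinterval of $[-M-1,M+1]$ of length $\eps$ contains one of them. Let
$\bar u_r$ be the mean of $u$ over $X+4rQ$, and pick one of these
intervals inside $[\bar u_r+\eps,\bar u_r+2\eps]$. By (R1), the fraction
of $X+4rQ$ on which $u>k$ tends to zero with $r$. Apply
Lemma~\ref{lem:DG} to $u(X+r\,\cdot)$ with $k^*=M+1$, so that
$\sigma=0$. We get $u\le\bar u_r+2\eps$ a.e.\ on $X+3rQ$ for small $r$.
The lower bound is symmetric.
\end{proof}

\section{Persistence of shocks}\label{sec:persist}

We now prove Theorem~\ref{thm:main}. The level $\xi$, with
$W(\xi)\ne0$, is fixed throughout.

\subsection{Cells}
We use linear coordinates on $\R^n$ in which $A^{(p)}(\xi)=p!\,e_p$ for
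$p=0,\dots,d$. As $\ell\to0$, the curve
\[
 A_\ell(z)=\bigl(\ell^{-p}A_p(\xi+\ell z)\bigr)_{p=0}^d
\]
tends to $(1,z,\dots,z^d)$ in $C^d([-1,1])$. Fix $i_0\ge1$ such that
$A_\ell$ satisfies \eqref{eq:V} for all $\ell\le\ell_0:=2^{-i_0}$.

Let $U$ be the largest open subset of $\Pi$ on which
$\abs{u-\xi}<\ell_0$ a.e. If $X\in\supp m_\xi\setminus J$, then $u-\xi$
takes both signs near $X$, and so $X\in U$ by Lemma~\ref{lem:cont}. It
is therefore enough to work in a compact set $K\subset U$. By
Lemma~\ref{lem:remez} and (R2), there is $\gamma\in(0,1)$ such that
\begin{equation}\label{eq:mod}
 \norm{u(\cdot+h)-u}_{L^1(K')}\le C\abs h^{2\gamma}
\end{equation}
for small $h$, where $K'\subset U$ is a compact neighborhood of $K$. Fix
\[
 0<\kappa\le\frac\gamma{10n^2},\qquad L=\lceil2/\kappa\rceil,\qquad
 a^*=30+20L .
\]

For integers $i,j$ with $i_0\le i\le4j$, put
\[
 s=2^{-j},\qquad \ell=2^{-i},\qquad b=\lfloor\kappa j\rfloor,\qquad
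 \delta=2^{-b}.
\]
The \emph{cells of type $(i,j)$} are the half-open boxes of the dyadic
grid with sides $s,s\ell,\dots,s\ell^d$. The one containing $X$ is
denoted by $Q_{i,j}(X)$. If $i'\ge i$ and $j'\ge j+2$, then
$R=Q_{i',j'}(X)$ and $Q=Q_{i,j}(X)$ satisfy $R\subset Q$ and
$5R\subset2Q$. We only consider cells that meet $K$, with $j$ large.

Let $\varphi_Q$ be a rescaled copy of a fixed smooth function, with
$\one_{4Q}\le\varphi_Q\le\one_{5Q}$. The \emph{filtered dissipation} is
\[
 N_Q(\zeta)=m_\zeta(\varphi_Q).
\]
Suppose $m_\xi(Q)>0$ and $a\in\{1,\dots,a^*\}$. We define the
\emph{gap} $H(Q,a)$ to be the component containing $\xi$ of the open set
\[
 \{\zeta:N_Q(\zeta)>j^{-a}N_Q(\xi)\}.
\]
It is contained in $(\xi-\ell_0,\xi+\ell_0)$, and
\begin{equation}\label{eq:gaposc}
 \abs{H(Q,a)}\le\osc(u;5Q).
\end{equation}
Let $\Lambda(Q)$ be the set of levels that consists of the endpoints of
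the gaps $H(Q,a)$ and the two levels $\xi\pm\delta\ell/2$. It has at
most $2a^*+2$ elements.

To pass to the \emph{units of $Q$}, map $Q$ onto the unit cube by a
translation and a diagonal dilation, put $z=(\zeta-\xi)/\ell$, and
multiply the measures by $s/(\ell\abs Q)$. Then \eqref{eq:kin} holds
with $A_\ell$ in place of $A$, so Section~\ref{sec:cube} applies. In
these units the filtered dissipation is
\begin{equation}\label{eq:Nhat}
 \widehat N_Q(z)=\frac s{\ell\abs Q}N_Q(\xi+\ell z),\qquad\text{and}\quad
 \bigl|\widehat N_Q'\bigr|\le C\ \text{ on }[-1,1].
\end{equation}

\subsection{Typical points}

\begin{lemma}\label{lem:typ}
For $m_\xi$-a.e.\ $X\in K$ the following holds for all large $j$. Let
$Q=Q_{i,j}(X)$ and $R=Q_{i',j'}(X)$, where $i'\ge i$ and
$j+2\le j'\le2j$. Then, for all integers $0\le l\le5j$ and all
$k\in\Lambda(Q)$,
\begin{gather}
 \abs Q+m_\xi(5Q)+\fint_{\xi-2^{-l}}^{\xi+2^{-l}}m_\zeta(5Q)\,d\zeta
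 \le j^8m_\xi(Q),\label{eq:Ta}\\
 \frac1{\abs Q}\int_{5Q}m_{u(Y)}(5Q)\,dY\le2^{-\gamma j}m_\xi(Q),
 \label{eq:Tb}\\
 \frac{\abs R}{m_\xi(R)}\le j^8\frac{\abs Q}{m_\xi(Q)},\qquad
 \frac{m_k(5R)}{m_\xi(R)}\le j^8\frac{m_k(2Q)}{m_\xi(Q)}.\label{eq:Tc}
\end{gather}
\end{lemma}

\begin{proof}
Cells with $m_\xi(Q)=0$ may be discarded. For any non-negative numbers
$g(Q)$, the cells of one type with $g(Q)>\lambda m_\xi(Q)$ have total
$m_\xi$-measure at most $\lambda^{-1}\sum_Qg(Q)$. The boxes $5Q$ of one
type overlap at most $5^n$ times.

The sum over $Q$ of the left-hand side of \eqref{eq:Ta} is bounded. So
for given $i,j,l$, \eqref{eq:Ta} fails on a set of measure at most
$Cj^{-8}$.

Let $Q_0$ be a box of type $(i,j)$ centered at the origin. The sum over
$Q$ of the left-hand side of \eqref{eq:Tb} is at most
\[
 C\int\varphi(Y)\,\frac{m_{u(Y)}(Y+10Q_0)}{\abs{Q_0}}\,dY,
\]
where $\varphi$ is a fixed cut-off function supported in $K'$ and equal
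to one near $K$. Apply Lemma~\ref{lem:key} with a density
$\rho\ge c\one_{10Q_0}/\abs{Q_0}$ supported in $11Q_0$. By
\eqref{eq:mod}, the sum is at most $C2^{-2\gamma j}$, uniformly in $i$.
So \eqref{eq:Tb} fails on a set of measure at most $C2^{-\gamma j}$.

For \eqref{eq:Tc}, fix $Q$, $k$ and $(i',j')$, and sum over the cells
$R\subset Q$. We have $\sum\abs R=\abs Q$ and
$\sum m_k(5R)\le5^nm_k(2Q)$. So the cells $R$ that violate
\eqref{eq:Tc} have total measure at most $Cj^{-8}m_\xi(Q)$.

For each $j$ there are $O(j^3)$ choices of the other indices. The
Borel--Cantelli lemma completes the proof.
\end{proof}

From now on $X$ is a point as in Lemma~\ref{lem:typ}, and all cells
contain $X$. All statements are meant for large $j$, and constants do
not depend on $i$ or $j$. We record two consequences of the lemma.

First, $u$ almost skips the gaps. If $u(Y)\in H(Q,a)$, then
$m_{u(Y)}(5Q)\ge j^{-a}m_\xi(Q)$. Hence \eqref{eq:Tb} gives
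\begin{equation}\label{eq:beta}
 \frac{\abs{\{u\in H(Q,a)\}\cap5Q}}{\abs Q}\le j^a2^{-\gamma j}.
\end{equation}
Second, a level that is weakly dissipated in $Q$ remains so in $R$.
Since $N_Q(\xi)\le j^8m_\xi(Q)$, \eqref{eq:Tc} shows that for
$k\in\Lambda(Q)$ and $30\le a\le a^*$,
\begin{equation}\label{eq:transfer}
 m_k(2Q)\le Cj^{-a}N_Q(\xi)\quad\Longrightarrow\quad
 N_R(k)\le(j')^{20-a}N_R(\xi).
\end{equation}
This applies in particular to the endpoints of $H(Q,a)$.

\subsection{Finding a shock}
Let $Q$ be of type $(i,j)$ with $i\le3j$, and let $30\le a\le a^*$. We
call the pair $(Q,a)$ \emph{fitted} if
$H(Q,a)\subset(\xi-\ell,\xi+\ell)$. A fitted pair is a \emph{shock cell}
if
\begin{equation}\label{eq:shock}
 \abs{H(Q,a)}\ge\delta\ell\qquad\text{and}\qquad
 \widehat N_Q(0)\ge\delta^{4n^2+2}.
\end{equation}

\begin{lemma}\label{lem:alt}
Suppose $(Q,a)$ is fitted but is not a shock cell, and let
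$R=Q_{i+b,j+2}(X)$. Then
$H(R,a-20)\subset(\xi-\delta\ell,\xi+\delta\ell)$.
\end{lemma}

\begin{proof}
We work in the units of $Q$, where $H(Q,a)=(k_-,k_+)$ with $k_-<0<k_+$.
If $k_+-k_-<\delta$, apply \eqref{eq:transfer} to $k_\pm$.

Suppose then that $k_+-k_-\ge\delta$, so that
$\widehat N_Q(0)<\delta^{4n^2+2}$. By \eqref{eq:Ta} with $l=i$,
$\int_{-1}^1\widehat N_Q\le2j^8\delta^{4n^2+2}$. The Lipschitz bound in
\eqref{eq:Nhat} then gives
$\max_{[-1,1]}\widehat N_Q\le Cj^4\delta^{2n^2+1}$. Also
$2^{-\gamma j}\le\delta^{10n^2}$. By Lemma~\ref{lem:iso} and
\eqref{eq:beta}, one of the sets $\{u>k_-\}\cap4Q$ and
$\{u<k_+\}\cap4Q$ has measure at most $Cj^4\delta^{n^2+1}$, which is
$o(\delta^{n^2})$. By symmetry, assume it is the first.

Lemma~\ref{lem:DG}, with $\delta/2$ in place of $\delta$, now gives
\[
 m_z(2Q)\le Cm_{k_+}(4Q)\le Cj^{-a}\widehat N_Q(0),\qquad
 k_-+\delta/2\le z\le k_+ .
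\]
But $m_0(2Q)\ge j^{-8}\widehat N_Q(0)$ by \eqref{eq:Ta}, so $z=0$ is not
in this range. Therefore $k_->-\delta/2$. It follows that
$k_+>\delta/2$, so $z=\delta/2$ is in the range. Apply
\eqref{eq:transfer} to the levels $k_-$ and $\delta/2$.
\end{proof}

The \emph{descent from scale $j_0$} is the following procedure. Start
with the fitted pair $(Q_{i_0,j_0}(X),a^*)$. As long as the current pair
is not a shock cell, replace $(i,j,a)$ by $(i+b,j+2,a-20)$. During the
first $L$ steps we have $a\ge30$ and
$i\le i_0+L\kappa(j_0+2L)\le3j_0$. So all these pairs are fitted, by
Lemma~\ref{lem:alt}.

For large $j_0$, the descent stops at a shock cell in fewer than $L$
steps. Indeed, for a fitted pair $\widehat N_Q$ falls below half of
$\widehat N_Q(0)$ somewhere in $[-1,1]$. So \eqref{eq:Nhat} and
\eqref{eq:Ta} give
\[
 j^{-8}s/\ell\le\widehat N_Q(0)\le C,
\]
that is, $i\le j+8\log_2j+C$. After $L$ steps we would have
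$i\ge2j_0-L$ and $j=j_0+2L$, which is impossible.

\subsection{Passing to smaller scales}

\begin{lemma}\label{lem:persist}
Let $(Q,a)$ be a shock cell of type $(i,j)$, and let $H=H(Q,a)$. There
is an interval $H^-$ with
\begin{equation}\label{eq:Hminus}
 \abs{H^-}\ge
 \begin{cases}(1-1/j)\abs H,&d=2,\\ j^{-9}\abs H,&d\ge3,\end{cases}
\end{equation}
such that $H^-\subset H(Q_{i',j'}(X),a')$ whenever
\[
 i_0\le i'\le i+4b,\qquad j+2\le j'\le j+b-2,\qquad 30\le a'\le a^*.
\]
\end{lemma}

\begin{proof}
We work in the units of $Q$, where $H=(k_-,k_+)\ni0$ has length $h$.
First let $R=Q_{i',j'}(X)$ with
\begin{equation}\label{eq:range}
 i\le i'\le i+4b,\qquad j+2\le j'\le j+b,
\end{equation}
and put $g(z)=m_z(\varphi_R)/m_0(\varphi_R)$.

\emph{Step 1: $g$ is almost a polynomial on $H$.} We have
$\abs{\nabla\varphi_R}\le C\delta^{-1-4d}$ and
$\abs R/\abs Q\ge\delta^{n+2dn}$. By \eqref{eq:Tc}, \eqref{eq:Ta} and
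\eqref{eq:shock},
\[
 m_0(\varphi_R)\ge j^{-16}\delta^{n+2dn}\,\widehat N_Q(0)
 \ge j^{-16}\delta^{n+2dn+4n^2+2}.
\]
For $z\in H$, the functions $\one_{\{u>z\}}$ and $\one_{\{u\ge k_+\}}$
differ only on $\{u\in H\}$. Define
\[
 P(z)=1+\int_0^zp\cdot A_\ell,\qquad
 p=-\frac1{m_0(\varphi_R)}\int_{\{u\ge k_+\}}\nabla\varphi_R .
\]
Since $(1+4d)+(n+2dn+4n^2+2)\le8n^2$, \eqref{eq:kin} and
\eqref{eq:beta} give
\begin{equation}\label{eq:poly}
 \sup_H\abs{g-P}\le Cj^{a+16}\,2^{-\gamma j}\delta^{-8n^2}
 \le Cj^{a+16}\,2^{-\gamma j/5}\le j^{-10}.
\end{equation}

\emph{Step 2: the interval $H^-$.} We find an interval $H^-\ni0$,
independent of $R$, that satisfies \eqref{eq:Hminus} and on which
\begin{equation}\label{eq:lower}
 g>j^{-7}.
\end{equation}

Let $d\ge3$. Apply \eqref{eq:Ta} to $R$, with $l$ chosen so that
$h\ell\le2^{-l}<2h\ell$. This gives $\fint_Hg\le Cj^8$. By
\eqref{eq:poly} and \eqref{eq:remez} with $I=H$, we get
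$\abs{P'}\le Cj^8/h$ on $H$. As $P(0)=1$, we may take
$H^-=H\cap(-j^{-9}h,j^{-9}h)$.

Let $d=2$. By \eqref{eq:transfer}, $g(k_\pm)\le j^{-10}$. Thus
$P(k_\pm)<j^{-6}$, while $P(0)=1$ and $P\ge-j^{-10}$ on $H$. The set
$\{z\in H:P(z)>j^{-6}\}$ is an interval. Otherwise $P'$ would take the
signs $+,-,+,-$ in this order and so have three zeros, contrary to
Lemma~\ref{lem:remez}. The rest of $H$ consists of two end intervals, on
which $\abs P\le j^{-6}$. If $I$ is one of them, \eqref{eq:remez} gives
\[
 \tfrac12\le P(0)-P(k_-)\le h\sup_H\abs{P'}\le C(h/\abs I)^3j^{-6}.
\]
Hence $\abs I\le Cj^{-2}h$. We may take for $H^-$ the smallest interval
containing $0$ and $[k_-+h/(2j),\,k_+-h/(2j)]$.

\emph{Step 3: conclusion.} For $i'\ge i$, the claimed inclusion follows
from \eqref{eq:lower}. Let $i'<i$, and suppose the inclusion fails.
Since both intervals contain $0$, an endpoint $k$ of
$H(Q_{i',j'}(X),a')$ lies in $H^-$. The cell $R=Q_{i,j'+2}(X)$ satisfies
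\eqref{eq:range}. Applying \eqref{eq:transfer} to $Q_{i',j'}(X)$ and $R$
gives $g(k)\le j^{-10}$, which contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(Q,a)$ be a shock cell of type $(i,j)$, with $j$ large, and run the
descent from scale $j+\lfloor b/2\rfloor$. It visits only types
$(i',j')$ with $j+2\le j'\le j+b-2$, and each step raises $i'$ by at
most $2b$. We claim that every pair it visits has $i'\le i+4b$, so that
its gap contains $H^-$ by Lemma~\ref{lem:persist}. This holds for the
first pair. If it holds for one pair, then, because that pair is fitted,
\[
 2^{1-i'}\ge\abs{H^-}\ge j^{-9}2^{-i-b}.
\]
So $i'\le i+2b$, and the claim holds for the next pair. The descent
therefore ends at a new shock cell whose gap contains $H^-$.

Repeating this, we obtain shock cells $(Q_\nu,a_\nu)$ of types
$(i_\nu,j_\nu)$ with $j_{\nu+1}\ge(1+\kappa/3)j_\nu$. Their gaps satisfy
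$H_{\nu+1}\supset H_\nu^-$.

For part {\bf a}, \eqref{eq:Hminus} gives
\[
 \abs{H_\nu}\ge\abs{H_1}\prod_{\nu'\ge1}(1-1/j_{\nu'})>0
 \qquad\text{for all }\nu .
\]
By \eqref{eq:gaposc}, the oscillation of $u$ at $X$ does not vanish.
Hence $X\in J$ by Lemma~\ref{lem:cont}. This holds for $m_\xi$-a.e.\
$X\in K$, so $m_\xi(\Pi\setminus J)=0$. Integrating in $\xi$ and using
(R1), we obtain \eqref{eq:RH}.

For part {\bf b}, \eqref{eq:Hminus} gives, in every dimension,
\[
 \log(1/\abs{H_\nu})\le C+9\sum_{\nu'<\nu}\log j_{\nu'}
 \le C(\log j_\nu)^2 .
\]
Write $s=2^{-j_\nu}$ and $\ell=2^{-i_\nu}$. Then
$\ell\ge\abs{H_\nu}/2\ge s^{o(1)}$, and
$\abs{Q_\nu}=s^n\ell^{dn/2}$. By \eqref{eq:shock}, the Lipschitz bound
in \eqref{eq:Nhat} and $\delta\ge s^\kappa$,
\[
 m(B_{Cs}(X))\ge\frac{\ell^2\abs{Q_\nu}}s\int_{-1}^1\widehat N_{Q_\nu}\,dz
 \ge s^{\,d+(8n^2+4)\kappa+o(1)} .
\]
Letting $\kappa\to0$ along a sequence shows that $X\in\Sigma$ for
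$m_\xi$-a.e.\ $X\in K$. Since $J\subset\Sigma$, we conclude that
$m_\xi(\Pi\setminus\Sigma)=0$.
\end{proof}

\section{The zero filter limit}\label{sec:limit}

We return to \eqref{eq:filter}. As in \cite{CKR}, let $\Phi\ge0$ be
bounded and non-increasing on $(0,\infty)$, with unit mass and finite
first moment. Let $\Phi_\alpha(r)=\alpha^{-1}\Phi(r/\alpha)$, and let
$w\ge0$ satisfy $\int\theta\otimes\theta\,dw=I$. For a convex
$\eta\in C^2$, the non-local dissipation is
\[
 D_\alpha=\sum_\pm\iint\bigl(-\Phi_\alpha'(r)\bigr)
 \int_{u_\alpha(t,x)}^{u_\alpha(t,x\pm r\theta)}
 \bigl(\eta'(\zeta)-\eta'(u_\alpha(t,x))\bigr)
 \bigl(\theta\cdot F'(\zeta)\bigr)_\pm\,d\zeta\,dr\,dw\ \ge0 .
\]

\begin{theorem}\label{thm:filter}
Assume \eqref{eq:W}. Let $u_\alpha$ and $u$ solve \eqref{eq:filter} and
\eqref{eq:cl} with the same data $u_0\in(L^1\cap L^\infty)(\R^d)$. As
$\alpha\to0$, $D_\alpha$ converges weakly-$*$ on $\Pi$ to a measure
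concentrated on a set of Hausdorff dimension at most $d$. If $d=2$, this
measure is the right-hand side of \eqref{eq:RH}.
\end{theorem}

\begin{proof}
By \cite[Theorems 3.4 and 4.2]{CKR}, \eqref{eq:filter} obeys the maximum
principle and is an $L^1$ contraction, and $u_\alpha\to u$ in
$C([0,T];L^1)$ when $u_0\in BV$. By density, the convergence holds for
our data as well. Let
$q_\pm(\theta,v)=\int_0^v\eta'\,(\theta\cdot F')_\pm\,d\zeta$. Multiply
\eqref{eq:filter} by $\eta'(u_\alpha)\varphi$, with
$\varphi\in C_c^\infty(\Pi)$, and integrate:
\begin{multline*}
 \int_\Pi D_\alpha\varphi=\int_\Pi\eta(u_\alpha)\pt\varphi\\
 +\sum_\pm\iint\bigl(-r\Phi_\alpha'(r)\bigr)\int_\Pi q_\pm(\theta,u_\alpha)
 \frac{\varphi(t,x\mp r\theta)-\varphi(t,x)}r\,dX\,dr\,dw .
\end{multline*}
The probability measures $-r\Phi_\alpha'(r)\,dr$ concentrate at $r=0$,
and $q_+-q_-=\theta\cdot Q_\eta$ when $Q_\eta(0)=0$. By the
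normalization of $w$, the right-hand side tends to $\mu_\eta(\varphi)$.
Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{Examples and higher dimensions}\label{sec:examples}

\subsection{Analytic fluxes}
For an analytic flux, \eqref{eq:W} holds exactly when the curve $F'$ is
not contained in a hyperplane. In particular, \eqref{eq:RH} holds for
all bounded entropy solutions of the two-dimensional Burgers equation
\[
 \pt u+\partial_{x_1}(u^2/2)+\partial_{x_2}(u^3/3)=0 .
\]

Some nondegeneracy is necessary. For the equation
$\pt u+\partial_{x_1}(u^2/2)=0$ in $\R^2$, the function
$u=-\operatorname{sign}(x_1-g(x_2))$ is a stationary entropy solution for
every continuous $g$. Its dissipation is a multiple of the measure
$dt\,dx_2$ lifted to the graph $x_1=g(x_2)$. If $g$ is a typical
Brownian path, this measure gives no mass to sets of dimension less than
$5/2$. Both parts of Theorem~\ref{thm:main} then fail.

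\subsection{Three or more space dimensions}
The assumption $d=2$ is used in only one place, in Step~2 of
Lemma~\ref{lem:persist}, to show that $\{P>j^{-6}\}$ is an interval. For
$d=3$ and $A=(1,z,z^2,z^3)$, the function
\[
 P(z)=z^2(1-z^2)
\]
is the dissipation profile of an admissible planar shock between the
states $-1$ and $1$. It vanishes at the interior level $0$, and the
shock can be split into two parallel shocks separated by a thin layer
where $u=0$. The proof of part {\bf b} shows that such splittings cannot
shrink the gap at an algebraic rate. We do not know whether they can
occur infinitely often on a set of positive dissipation, and
\eqref{eq:RH} remains open for $d\ge3$.

\begin{thebibliography}{99}

\bibitem{BM}
S.~Bianchini and E.~Marconi.
\newblock On the structure of $L^\infty$-entropy solutions to scalar
conservation laws in one-space dimension.
\newblock {\em Arch. Ration. Mech. Anal.}, 226:441--493, 2017.

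\bibitem{CDH}
G.~M. Coclite, N.~De~Nitti, and K.~Huang.
\newblock Singular limit for a class of nonlocal conservation laws via
compensated compactness.
\newblock arXiv:2511.15631.

\bibitem{CKR}
G.~M. Coclite, K.~H. Karlsen, and N.~H. Risebro.
\newblock Upwind filtering of scalar conservation laws.
\newblock arXiv:2501.18340.

\bibitem{DOW}
C.~De~Lellis, F.~Otto, and M.~Westdickenberg.
\newblock Structure of entropy solutions for multi-dimensional scalar
conservation laws.
\newblock {\em Arch. Ration. Mech. Anal.}, 170:137--184, 2003.

\bibitem{DR}
C.~De~Lellis and T.~Rivi\`ere.
\newblock The rectifiability of entropy measures in one space dimension.
\newblock {\em J. Math. Pures Appl.}, 82:1343--1367, 2003.

\bibitem{Ga}
G.~P. Galdi.
\newblock {\em An introduction to the mathematical theory of the
Navier--Stokes equations}.
\newblock Springer, second edition, 2011.

\bibitem{KP}
A.~Keimer and L.~Pflug.
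\newblock Nonlocal approximation principle for entropy solutions of
scalar conservation laws.
\newblock arXiv:2605.00635.

\bibitem{Kr}
S.~N. Kru\v{z}kov.
\newblock First order quasilinear equations with several independent
variables.
\newblock {\em Mat. Sb. (N.S.)}, 81(123):228--255, 1970.

\bibitem{LPT}
P.-L. Lions, B.~Perthame, and E.~Tadmor.
\newblock A kinetic formulation of multidimensional scalar conservation
laws and related equations.
\newblock {\em J. Amer. Math. Soc.}, 7:169--191, 1994.

\bibitem{Ma1}
E.~Marconi.
\newblock The rectifiability of the entropy defect measure for Burgers
equation.
\newblock {\em J. Funct. Anal.}, 283, 2022.

\bibitem{Ma2}
E.~Marconi.
\newblock On the structure of weak solutions to scalar conservation laws
with finite entropy production.
\newblock {\em Calc. Var. Partial Differential Equations}, 61, 2022.

\bibitem{Pe}
B.~Perthame.
\newblock Uniqueness and error estimates in first order quasilinear
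conservation laws via the kinetic entropy defect measure.
\newblock {\em J. Math. Pures Appl.}, 77:1055--1064, 1998.

\bibitem{Se}
D.~Serre.
\newblock Divergence-free positive symmetric tensors and fluid dynamics.
\newblock {\em Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire},
35:1209--1234, 2018.

\bibitem{SS}
D.~Serre and L.~Silvestre.
\newblock Multi-dimensional Burgers equation with unbounded initial
data: well-posedness and dispersive estimates.
\newblock {\em Arch. Ration. Mech. Anal.}, 234:1391--1411, 2019.

\bibitem{Si}
L.~Silvestre.
\newblock Oscillation properties of scalar conservation laws.
\newblock {\em Comm. Pure Appl. Math.}, 72:1321--1348, 2019.

\bibitem{TT}
E.~Tadmor and T.~Tao.
\newblock Velocity averaging, kinetic formulations, and regularizing
effects in quasi-linear PDEs.
\newblock {\em Comm. Pure Appl. Math.}, 60:1488--1521, 2007.

\bibitem{Vo}
A.~I. Vol'pert.
\newblock The spaces $BV$ and quasilinear equations.
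\newblock {\em Mat. Sb. (N.S.)}, 73(115):255--302, 1967.

\end{thebibliography}

\end{document}
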